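# Critical spatial heavy-tailed networks: Metric structure of maximal components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical window of scale-free percolation on the discrete torus, together with the scaling limit of its largest components as measured metric spaces. The result holds in every dimension, for an open range of parameters in which the degree exponent $\tau$ lies in $(3,4)$. The limit belongs to the heavy-tailed universality class found for non-spatial graphs by Bhamidi, van der Hofstad and Sen. It is, however, the limit associated with a different exponent $\tau_*>\tau$, which solves an explicit quadratic equation. Thus the universality class extends to networks with geometry, while the conjecture that the degree exponent determines the critical scaling fails for them.

## 1. Introduction

A central question about a network model is the shape of its components at the point where a giant emerges. For power-law degrees, the physics literature [CAH, BBCHS] predicts the following answer.

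> *For degree exponent $\tau\in(3,4)$, the largest critical components have size $n^{(\tau-2)/(\tau-1)}$ and distances of order $n^{(\tau-3)/(\tau-1)}$, whatever the other features of the model.*

For Erdős–Rényi graphs, the limits of the component sizes and of the metric structure were found in [A] and [ABG]. The heavy-tailed metric limits were constructed in [BHS] for rank-one graphs; see also [BDW, CG]. Bhamidi, Dhara, van der Hofstad and Sen [BDHS], building on [BBSW], proved a universality theorem for these limits and applied it to graphs with given degrees.

All these models are locally tree-like and have no geometry. For homogeneous geometric models, Erdős–Rényi limits are known on the hypercube [BBN], for cluster sizes on high-dimensional tori [BN], and for long-range percolation with non-summable kernels [CMS]. The standard geometric models with heavy tails are scale-free percolation [DHH] and its continuum counterpart, the geometric inhomogeneous random graph [BKL]. Embedded scale-free networks of high enough dimension have been expected to keep the non-spatial exponents [W+]. The rigorous results for marked spatial models [DH, CD] require the influence of the marks to be bounded.

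This paper makes three contributions.

▷ **Scaling limit.** We prove that critical scale-free percolation on the torus converges to the limit of [BHS] (Theorem 2.1). To our knowledge, it is the first geometric model with a summable kernel shown to lie in this class. No spread-out assumption is needed.

▷ **Exponents.** Sizes, distances and the width of the window are governed by an exponent $\tau_*\in(\tau,4)$ that also depends on the decay of the kernel.

▷ **Effective weights.** The clusters attached to a hub start close together and overlap. We prove that a hub of weight $w$ therefore acts as a vertex of weight $(C+o(1))w^g$, for an explicit $g<1$ (Theorem 2.2).

### 1.1. Organization of the paper

Section 2 states the results and Section 3 discusses them. Section 4 describes the limit objects. Section 5 studies graphs with a cut-off kernel. Sections 6 and 7 determine the effective weights, first up to constants and then exactly. Section 8 proves Theorem 2.1.

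## 2. Critical scale-free percolation on the torus

### 2.1. Metric structure of the critical components

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ and $n=L^d$, and write $|x|$ for the sup-norm distance from $x$ to $0$. The vertices carry i.i.d. weights with $\mathbb P(W_x>w)=w^{-q}$ for $w\ge1$. Put $J(x)=|x|^{-d-\sigma}$ for $x\neq0$, and $J(0)=0$. Given the weights, each pair $x\ne z$ is joined independently with probability
$$1-\exp\big(-\beta W_xW_zJ(x-z)\big).$$
With $s=\sigma/d$, the degree exponent is $\tau=1+q(1+s)$ [DHH, Theorem 2.2].

**Assumption 1.** $d\geq1$, $0<\sigma<\min(2,d/6)$, and
$$\frac{2}{1-s}<q<\frac{3(1-2s)}{1-s}.$$

This assumption is in force throughout. Constants in $\lesssim$ and $\asymp$ depend only on $d,\sigma,q$ and on parameters declared fixed.

For $\delta>1+s$, set
$$p=\delta+1,\qquad a=\frac{s}{\delta-1-s},\qquad g=1-a(\delta-1)=1-s-sa,\qquad \kappa=1-\frac{s\delta}{\delta-1}.$$
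As $\delta$ increases from $(1+2s)/(1-s)$ to $2$, the product $pg$ increases from $2$ to $3(1-2s)/(1-s)$. We let $\delta$ be the unique solution of $pg=q$ in this interval, that is, of
$$(\delta+1)\big((1-s)\delta-1\big)=q(\delta-1-s).\tag{2.1}$$
Direct computation gives
$$ap<1,\qquad \kappa>0,\qquad g=\frac{\kappa}{\kappa+s},\qquad 2<q<q(1+s)<p<3.\tag{2.2}$$
Define $\tau_*=\delta+2$, so that $3<\tau<\tau_*<4$, and put
$$\alpha=\frac1{\tau_*-1},\qquad \rho=\frac{\tau_*-2}{\tau_*-1},\qquad \eta=\frac{\tau_*-3}{\tau_*-1}.$$
Note that $s<1-2/q<\eta$.

Let $\Gamma_1<\Gamma_2<\cdots$ be a unit-rate Poisson process, and set
$$\theta_i=\Gamma_i^{-\alpha},\qquad Z=\lim_{\varepsilon\downarrow0}\Big(\sum_i\theta_i^2\mathbf 1_{\{\theta_i>\varepsilon\}}-\mathbb E\sum_i\theta_i^2\mathbf 1_{\{\theta_i>\varepsilon\}}\Big).$$
Since $1/3<\alpha<1/2$, the limit exists in probability and $\boldsymbol\theta\in\ell^3\setminus\ell^2$ almost surely.

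Let $\mathscr C_{(j)}$ be the $j$-th largest component, with the graph distance and the uniform probability measure. For a measured metric space $M$, write $cM$ for the same space with distances multiplied by $c$. The limits $\xi_j$ and $\mathscr M_j$ below are defined in Section 4.

**Theorem 2.1.** *There are deterministic sequences $V_n\asymp n^\rho$, $D_n\asymp n^\eta$ and $\beta_n(\lambda)\asymp1$, $\lambda\in\mathbb R$, with*
$$\big(\beta_n(\lambda)-\beta_n(0)\big)/\lambda\asymp n^{-\eta}\qquad(\lambda\neq0),$$
*such that for each fixed $\lambda$, at $\beta=\beta_n(\lambda)$,*
$$\Big(V_n^{-1}|\mathscr C_{(j)}|,\ D_n^{-1}\mathscr C_{(j)}\Big)_{j\ge1}\xrightarrow{d}\Big(\xi_j(\boldsymbol\theta,\lambda+Z),\ \mathscr M_j(\boldsymbol\theta,\lambda+Z)\Big)_{j\ge1}.$$
*The convergence is in the product topology, with the Gromov-weak topology on each metric space.*

**Remark 1.** The right side is also the limit of the non-spatial rank-one graph with i.i.d. Pareto weights and degree exponent $\tau_*$. Since $\tau_*>\tau$, sizes and distances exceed the conjectured values by a power of $n$. For example, $d=1$, $\sigma=0.1$ and $q=2.4$ give $\tau=3.64$ and $\tau_*\approx3.716$.

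### 2.2. Mesoscopic properties: the effective weight of a hub

For $1\le r\le L$, let $J_r=(J-r^{-d-\sigma})_+$. Let $G_r$ be the multigraph that has, given the weights, $\mathrm{Poisson}(\beta W_xW_zJ_r(x-z))$ edges between $x$ and $z$. We call its components *clusters*. Write $K_x$ for the cluster of $x$ and $W(K)$ for the total weight of $K$. Define
$$\chi_r=\mathbb E[W_0W(K_0)],\qquad y_r(w)=\mathbb E[W(K_0)\mid W_0=w],\qquad \ell(w)=w^{(1-g)/\sigma}.$$
From now on, $L$ is large and $\beta$ lies in the interval
$$I_n=\{\beta:\ \tfrac12L^\sigma\le\beta\chi_L\le2L^\sigma\},$$
which will contain the critical window. Given $\beta_*$, call a sequence of parameters $(L,\beta,w,r)$ *admissible* if $\beta\to\beta_*$, $w\to\infty$ and $r/\ell(w)\to\infty$.

**Theorem 2.2 (Effective weights).** *There is a constant $C(\beta_*)\asymp1$ such that $y_r(w)/(w^g\chi_r)\to C(\beta_*)$ along every admissible sequence.*

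### 2.3. Overview of the proof

*Blobs.* Since $J=J_L+L^{-d-\sigma}$ away from $0$, the full graph is a rank-one graph on the clusters of $G_L$. We use these clusters as blobs in the universality theorem of [BDHS]. The largest blobs are the clusters of the largest hubs, so their sizes come from Theorem 2.2.

*Screening.* An upper bound on the tail of the cluster size bounds the effective weights from above. This limits the overlap of clusters, and so bounds the effective weights from below. Effective hubs in turn improve the upper bound on the tail. One round of this argument replaces a constant $A$ by $CA^{(ap)^2}$, and $ap<1$.

*Exact asymptotics.* At scale $\ell(w)$, the density of the cluster of a hub solves a semilinear nonlocal equation, whose nonlinearity is generated by much smaller hubs. A comparison principle shows that the upper and lower limits $C_\pm$ in Theorem 2.2 satisfy $C_+/C_-\le(C_+/C_-)^{ap}$. Hence they are equal.

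## 3. Discussion

*Dimension.* The effective dimension $2d/\sigma$ of our model exceeds the upper critical dimension $2(\tau-1)/(\tau-3)$ considered in [W+]. The change of exponents is therefore not a low-dimensional effect. A different mechanism, triadic closure in non-spatial graphs, is studied in [C].

*Origin of the methods.* The cut-off kernel, differentiation in $r$, and the use of Harris's inequality for the resulting errors follow Hutchcroft's work on homogeneous long-range percolation [H]. Tree-graph and triangle bounds go back to [AN], and our external fields are the ghost fields of [AB]. Locating the window through a susceptibility follows [B+, BBN]. The quantity $\mathrm{Cap}$ below resembles branching capacity [Z], and equation (7.4) is of the type familiar from superprocesses [LG].

*Open problems.*

1. We do not treat $q$ outside Assumption 1. For $q>3(1-2s)/(1-s)$ we expect the Erdős–Rényi limit, although the third moment of the degrees may be infinite.
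2. As in [BDHS], the topology is the Gromov-weak one. Gromov–Hausdorff–Prokhorov convergence would need a global lower mass bound.
3. We expect distances in the minimal spanning tree of the supercritical model to have order $n^\eta$, with $\eta$ as above.

## 4. Convergence of metric spaces and limit objects

Gromov-weak convergence means that, for each $k$, the matrix of distances between $k$ independently sampled points converges in law.

For a non-increasing $\boldsymbol\theta\in\ell^3\setminus\ell^2$, take independent exponential variables $E_i$ of rates $\theta_i$, and consider the process
$$t\mapsto\lambda t+\sum_i\theta_i\big(\mathbf 1_{\{E_i\le t\}}-\theta_it\big).$$
Let $\xi_1(\boldsymbol\theta,\lambda)>\xi_2(\boldsymbol\theta,\lambda)>\cdots$ be the lengths of its excursions above past minima. There are no ties [DHLS]. The space $\mathscr M_j(\boldsymbol\theta,\lambda)$ is the one in [BHS, Theorem 1.8]. It is a tilted inhomogeneous continuum random tree, built from the jumps in the $j$-th excursion, with finitely many pairs of points identified.

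Let $\mathbf x=\mathbf x^{(n)}$ be a finite non-increasing sequence of masses, and put $\varsigma=\sum x_i^2$. Join each pair $i\ne i'$ independently with probability $1-e^{-t_nx_ix_{i'}}$. Let $\mathcal C_j$ be the component with the $j$-th largest mass.

Now replace vertex $i$ by a *blob*, that is, a finite metric space with a probability measure $\mu_i$. Attach each edge, with length one, at independent points sampled from the measures of its two blobs. Give the resulting space $\mathcal C_j^{\rm bl}$ the probability measure proportional to $\sum_{i\in\mathcal C_j}x_i\mu_i$. Let $u_i$ be the mean distance between two independent samples from $\mu_i$, and put $\bar u_j=\sum_{i\in\mathcal C_j}x_iu_i/\sum_{i\in\mathcal C_j}x_i$.

**Theorem 4.1** ([AL, BHS, BDHS]). *Suppose that $\varsigma\to0$, that $\mathbf x/\varsigma\to\boldsymbol\theta\notin\ell^2$ in $\ell^3$, and that $t_n-1/\varsigma\to\lambda$.*

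*(a) The masses of $(\mathcal C_j)_j$ converge in law in $\ell^2$ to $(\xi_j(\boldsymbol\theta,\lambda))_j$.*

*(b) Suppose also that the maximal blob diameter is $o_{\mathbb P}((1+\bar u_j)/\varsigma)$ for every $j$. Then, jointly with (a), $\big(\frac{\varsigma}{1+\bar u_j}\mathcal C_j^{\rm bl}\big)_j\xrightarrow{d}(\mathscr M_j(\boldsymbol\theta,\lambda))_j$.*

Part (a) is [AL, Proposition 7]. Part (b) is [BDHS, Theorem 5.2], applied conditionally on the vertex sets of the components. Its hypotheses are supplied by [BHS, Section 5], as explained in [BDHS, Section 7.5].

## 5. The cut-off graphs

### 5.1. Correlation inequalities

Put $\varphi(x)=e^{-x}-1+x$. In $G_r$, define
$$T_r(x)=\mathbb E[W_0W_x\mathbf 1_{\{0\leftrightarrow x\}}],\qquad m_r(h)=\mathbb E[W_0(1-e^{-hW(K_0)})],$$
$$\psi_r(h)=\mathbb E[W_0\varphi(hW(K_0))],\qquad \Delta_r(h)=\mathbb E[W_0W(K_0)(1-e^{-hW(K_0)})].$$
Thus $\chi_r=\|T_r\|_1$. For a *field* $f:\mathbb T\to[0,\infty)$, put $f(K)=\sum_{z\in K}f(z)W_z$. If each $z$ is marked independently with probability $1-e^{-f(z)W_z}$, then $K$ contains a mark with probability $1-e^{-f(K)}$.

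The graph is an increasing function of independent weights and independent edge variables, so Harris's inequality applies. We also use three further facts.

**(C1)** Condition on $K_u$, with its weights and edges. The weights outside $K_u$ are then independent, and their laws are tilted by decreasing functions. Hence the graph outside $K_u$ is stochastically dominated by $G_r$. For a non-negative increasing functional $\Phi$ of $K_v$, the *defect*
$$\mathbb E\Phi-\mathbb E[\Phi\mathbf 1_{\{v\notin K_u\}}\mid K_u]$$
is therefore non-negative. It is additive in $\Phi$. The same holds for the model with weights $W_x\mathbf 1_{\{W_x\le c\}}$.

**(C2)** Condition on the weights in a finite set. Consider the event that given pairs in this set are joined by paths whose interiors are disjoint and avoid the set. Its probability is at most the product of the probabilities $\mathbb P(u\leftrightarrow v\mid W_u,W_v)$. Paths from the set to a mark can be included in the same way. This is the BK inequality on a product space [AGH].

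**(C3)** Given the graph without $x$, the probability that $x\leftrightarrow z$ has the form $1-e^{-cW_x}$. This is at most $W_x$ times its value at $W_x=1$. Therefore
$$\mathbb P(x\leftrightarrow z\mid W_x,W_z)\le W_xW_zT_r(x-z),\qquad \mathbb E[W_z\mathbf 1_{\{x\leftrightarrow z\}}\mid W_x]\le W_xT_r(x-z).$$
Likewise $y_r(w)\le w\chi_r$ and $T_r(x)\lesssim\mathbb P(0\leftrightarrow x)$.

If $0\leftrightarrow x$ and $K_0$ contains a mark, then some vertex has three disjoint, possibly trivial, paths to $0$, to $x$ and to a mark. By (C2),
$$\Delta_r(h)\le\mathbb E\big[y_r(W)^2(1\wedge hy_r(W))\big].\tag{5.1}$$
We combine this with an elementary bound. If $2<t<3$ and $\mathbb P(X>x)\le bx^{-t}$ for all $x>0$, then
$$\mathbb E[X^2(1\wedge hX)]\le C_t\,b\,h^{t-2}.\tag{5.2}$$

### 5.2. Analysis of the susceptibility

Let $B_r=\{x:|x|<r\}$, so that $r^d\le|B_r|\lesssim r^d$. Put
$$k_r=\beta(d+\sigma)r^{-d-\sigma-1}\mathbf 1_{B_r},\qquad \bar k_r=\|k_r\|_1\asymp\beta r^{-1-\sigma}.$$
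The graph $G_1$ has no edges. As $r$ grows, an edge $uv$ is added at rate $W_uW_vk_r(u-v)$. Hence
$$\partial_rT_r=T_r*k_r*T_r-\mathcal E_r,\tag{5.3}$$
where
$$\mathcal E_r(x-z)=\sum_{u,v}k_r(u-v)\Big(T_r(x-u)T_r(v-z)-\mathbb E\big[W_xW_uW_vW_z\mathbf 1_{\{x\leftrightarrow u,\ v\leftrightarrow z,\ u\not\leftrightarrow v\}}\big]\Big).$$
By (C1), $\mathcal E_r\ge0$. Define $\epsilon_r\in[0,1]$ by $\|\mathcal E_r\|_1=\bar k_r\chi_r^2\epsilon_r$. Then
$$-\partial_r(1/\chi_r)=\bar k_r(1-\epsilon_r).\tag{5.4}$$
Let $\zeta=\min\{\sigma,\ (d(q-2)-\sigma q)/2\}$, which is positive by Assumption 1.

**Lemma 5.1.** *Uniformly in $\beta\in I_n$ and $1\le r\le L$,*
$$\beta\asymp1,\qquad\chi_r\asymp r^\sigma,\qquad\epsilon_r\lesssim r^{-\zeta},\qquad\sum_xT_r(x)e^{c|x|/r}\lesssim r^\sigma$$
*for some $c>0$. Moreover, $T_L(x)\lesssim(1+|x|)^{\sigma-d}$.*

*Proof.* Let $S>0$ and $X_v=W_v(W(K_v)\wedge S)$. Then $\mathbb EX_0\ge\chi_r-2\Delta_r(1/S)$. Harris's inequality gives
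$$|B_r|\chi_r^2(1-\epsilon_r)\ge\sum_{v\in B_r}\mathbb E[X_0X_v\mathbf 1_{\{0\not\leftrightarrow v\}}]\ge|B_r|(\mathbb EX_0)^2-2S^2\Delta_r(1/S).$$
Take $S^2=|B_r|\chi_r$. By (5.1), (5.2) and $y_r(w)\le w\chi_r$,
$$\epsilon_r\le6\Delta_r(1/S)/\chi_r\lesssim\chi_r^{q/2}r^{-d(q-2)/2}.\tag{5.5}$$

Counting paths gives $\chi_L\le\sum_{j\ge0}(\mathbb EW^2)^{j+1}(\beta\|J\|_1)^j$, so $\beta\gtrsim1$ on $I_n$. Put $x(r)=1/(\beta\chi_r)$, and choose a constant $c_0\le1/4$ with $\bar k_r/\beta\ge4c_0\sigma r^{-1-\sigma}$. By (5.5), there is a constant $r_0$ such that $\epsilon_r\le1/2$ whenever $r\ge r_0$ and $x(r)\ge c_0r^{-\sigma}$. At such $r$, (5.4) gives $-x'(r)\ge2c_0\sigma r^{-1-\sigma}$.

Since $x(L)\ge2c_0L^{-\sigma}$, continuity downwards from $L$ shows that $x(r)\ge2c_0r^{-\sigma}$ on $[r_0,L]$. As $\chi_r\ge1$ is increasing, we obtain $\beta\lesssim1$ and $\chi_r\lesssim r^\sigma$. Now (5.5) gives $\epsilon_r\lesssim r^{-\zeta}$, and integrating (5.4) gives $\chi_r\gtrsim r^\sigma$.

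For the exponential moment, fix $R\le L$ and $b\le1/R$, and put $\omega(x)=\cosh(bL\sin(\pi x_1/L))$. The addition formulas give
$$\omega(x+z)+\omega(x-z)\le2\omega(x)\omega(z).$$
Let $\tilde\chi_r=\sum_x\omega(x)T_r(x)$. The kernels in (5.3) are symmetric and $\omega\ge1$. So for $r\le R$,
$$\partial_r\tilde\chi_r\le\bar k_r(1+Cb^2r^2)\tilde\chi_r^2-\bar k_r\chi_r^2\epsilon_r.$$
Consequently $D(r)=1/\chi_r-1/\tilde\chi_r$ satisfies $D(1)=0$ and
$$D'\le Cb^2r^2\bar k_r+2\bar k_r\chi_r\epsilon_rD.$$
Since $\sigma<2$ and $\bar k_r\chi_r\epsilon_r\lesssim r^{-1-\zeta}$, Grönwall's inequality gives $\chi_RD(R)\lesssim b^2R^2$. Thus $\tilde\chi_R\le2\chi_R$ when $b$ is a small multiple of $1/R$. Summing over the coordinate directions proves the exponential bound.

Finally, (5.3) now gives $\partial_rT_r(x)\lesssim r^{\sigma-d-1}e^{-c|x|/r}$. Integration proves the last claim. ∎

**Lemma 5.2.** *On $I_n$, we have $\partial_\beta\chi_L\asymp\chi_L^2$.*

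*Proof.* Write $\chi=\chi_L$ and $T=T_L$. We have
$$\partial_\beta\chi=\sum_bJ_L(b)\big(\chi^2-D(b)\big),\qquad D(b)=\chi^2-\mathbb E[W_0W(K_0)W_bW(K_b)\mathbf 1_{\{0\not\leftrightarrow b\}}]\ge0.$$
It suffices to find $b\neq0$ of bounded norm with $D(b)\le\chi^2/2$.

Take an independent copy $\tilde G$ of $G_L$, with weights $\tilde W$. For each $v\notin K_0$, sample trial edges from $v$ to $K_0$ using the weight $\tilde W_v$. Call $v$ *spoiled* if it lies in $K_0$ or has a trial edge. Given $K_0$, the true weight of $v\notin K_0$ has the law of $\tilde W_v$ conditioned on $v$ being unspoiled. So the graph outside $K_0$ can be coupled to agree with $\tilde G$ on the unspoiled vertices.

A connection in $\tilde G$ is lost only if it passes through a spoiled vertex. By (C2) and (C3),
$$D(b)\le\chi\sum_vT(v-b)\,\mathbb E\big[\tilde W_v^2\,W_0W(K_0)\mathbf 1_{\{v\text{ spoiled}\}}\big].$$
If $x\in K_0$ and $v$ is spoiled, then some $u$ has disjoint paths to $0$, $x$ and $v$. These paths lie either in $G_L$, or in the graph in which $v$ has weight $\tilde W_v$ and uses its trial edges. Hence
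$$\mathbb E\big[W_0W(K_0)\mathbf 1_{\{v\text{ spoiled}\}}\mid\tilde W_v\big]\le2\chi\sum_uT(u)\,\mathbb E\big[W^2\big(1\wedge W\tilde W_vT(u-v)\big)\mid\tilde W_v\big].$$

Assumption 1 allows us to choose $\vartheta$ with $2s/(1-s)<\vartheta<q-2$. Using $1\wedge x\le x^\vartheta$ and Lemma 5.1, we get
$$D(b)\lesssim\chi^2\,(T*T^\vartheta*T)(b)\lesssim\chi^2|b|^{2\sigma-\vartheta(d-\sigma)}.$$
The exponent is negative, which completes the proof. ∎

### 5.3. External fields

For a field $f$, define
$$U_r[f](x)=\mathbb E[W_x(1-e^{-f(K_x)})],\qquad \mathrm{Cap}_r[f]=\|U_r[f]\|_1/\chi_r.$$
The functional $\mathrm{Cap}_r$ is increasing, subadditive and $1$-Lipschitz for $\|\cdot\|_1$. The derivative of $U_r[f]$ in $f$ is the operator with kernel
$$T_r^f(x,u)=\mathbb E[W_xW_u\mathbf 1_{\{x\leftrightarrow u\}}e^{-f(K_x)}]\le T_r(x-u).$$

**Lemma 5.3.** *We have*
$$\partial_rU_r[f]=T_r^f(k_r*U_r[f])-e_r,\qquad 0\le e_r\le\mathcal E_r*f.\tag{5.6}$$
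*Moreover, for $r\le R\le L$ and $S>0$,*
$$\mathrm{Cap}_R[f]\le e^{Cr^{-\zeta}}\mathrm{Cap}_r[f],\tag{5.7}$$
$$\partial_r\mathrm{Cap}_r[f]\ge-\frac{C\|f\|_1}{r}\Big(r^{-\zeta}+\frac{S\|f\|_1}{r^d}+\frac{\Delta_r(1/S)}{\chi_r}\Big).\tag{5.8}$$

*Proof.* Write $U=U_r[f]$. Adding one edge gives
$$\partial_rU(x)=\sum_{u,v}k_r(u-v)\,\mathbb E\big[W_xW_u\mathbf 1_{\{u\in K_x\}}e^{-f(K_x)}\,W_v(1-e^{-f(K_v)})\mathbf 1_{\{v\notin K_x\}}\big].$$
The functionals $W_v(1-e^{-f(K_v)})$ and $W_v\varphi(f(K_v))$ are increasing and sum to $W_vf(K_v)$. By (C1), the defect of the first lies between $0$ and the defect of $W_vf(K_v)$. This proves (5.6).

Summing (5.6) gives $\partial_r\|U\|_1\le\bar k_r\chi_r\|U\|_1$. Together with (5.4), this proves (5.7).

For (5.8), write $\sum_xT_r^f(x,u)=\chi_r-H(u)$, where
$$H(u)=\mathbb E[W_uW(K_u)(1-e^{-f(K_u)})]\le SU(u)+2\Delta_r(1/S).$$
Using (5.6) and $\|U\|_1\le\chi_r\|f\|_1$, we obtain
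$$\partial_r\|U\|_1\ge\bar k_r\chi_r\|U\|_1-\bar k_r\chi_r^2\|f\|_1\Big(\epsilon_r+\frac{S\|f\|_1}{|B_r|}+\frac{2\Delta_r(1/S)}{\chi_r}\Big).$$
Since $\partial_r\chi_r\le\bar k_r\chi_r^2$, (5.8) follows. ∎

The edges of a vertex of weight $w$ at $0$ act on the rest of the graph as marks with field $\beta wJ_r$. Deleting the vertex $0$ from $G_r$ lowers the expected weight connected to a mark by at most $\mathbb EW(K_0)\le\chi_r$. Hence
$$\big|y_r(w)-w-\chi_r\mathrm{Cap}_r[\beta wJ_r]\big|\le\chi_r.\tag{5.9}$$

## 6. Screening of hubs: estimates up to constants

**Proposition 6.1.** *We have $y_r(w)\lesssim w+w^gr^\sigma$. Moreover, $y_r(w)\gtrsim w^gr^\sigma$ when $w$ and $r/\ell(w)$ are large enough.*

Let $A\ge1$ be the smallest number such that
$$m_L(h)\le(Ah)^{1/\delta}\qquad\text{for all }h>0.$$
It is finite because the torus is finite. Put
$$B=A^{ap},\qquad S_r=(Br^{\sigma\delta})^{1/(\delta-1)}.$$
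No implicit constant in this section depends on $A$. We will show that $A\lesssim1$.

### 6.1. Upper bound on effective weights

**Lemma 6.2.** *For $w\ge1$, define $r_1$ by $r_1^\sigma=A^{-a}w^{1-g}$. There is $c>0$ such that, for $t\le R\le L$,*
$$\mathrm{Cap}_R[wJ\mathbf 1_{B_t}]\lesssim A^aw^g\big(1\wedge(t/r_1)^c\big).\tag{6.1}$$
*Consequently,*
$$y_r(w)\lesssim w+A^aw^gr^\sigma,\qquad \Delta_r(h)/\chi_r\lesssim r^{-\sigma}+(hS_r)^{\delta-1}.\tag{6.2}$$

*Proof.* Let $h=wr^{-d-\sigma}$. Bound $U_r[h\mathbf 1_{B_r}]$ by $m_L(h)$ on $B_{(k+1)r}$, and by $hT_r*\mathbf 1_{B_r}$ elsewhere. For $k\geq1$, Lemma 5.1 gives
$$\mathrm{Cap}_r[h\mathbf 1_{B_r}]\lesssim hr^d(k^dx+e^{-ck}),\qquad x=\frac{(Ah)^{1/\delta}}{hr^\sigma}=(r/r_1)^{\sigma/(a\delta)}.$$
If $x\le1$, take $k=1+c^{-1}\log(1/x)$. Otherwise use $\mathrm{Cap}_r[f]\le\|f\|_1$. Since $a\delta<1$, there is $\sigma'>\sigma$ such that
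$$\mathrm{Cap}_r[h\mathbf 1_{B_r}]\lesssim wr^{-\sigma}\big(1\wedge(r/r_1)^{\sigma'}\big).$$
By (5.7), the same bound holds for $\mathrm{Cap}_R$ when $R\ge r$.

Now $wJ\mathbf 1_{B_t}\lesssim\sum_r wr^{-d-\sigma}\mathbf 1_{B_r}$, where the sum runs over $r=2^{-j}t>1$. Subadditivity and $wr_1^{-\sigma}=A^aw^g$ give (6.1).

The first bound in (6.2) follows from (5.9). The second follows from (5.1) and (5.2), since $\mathbb EW^2<\infty$ and $\mathbb P(A^aW^g>x)\le Bx^{-p}$. ∎

### 6.2. Weak fields are not screened

**Lemma 6.3.** *If $\|f\|_1\le\iota r^d/S_r$ with $\iota\le1$, then for $r\le R\le L$,*
$$\mathrm{Cap}_R[f]\ge\mathrm{Cap}_r[f]-C\|f\|_1\big(r^{-\zeta}+\iota^{1-1/\delta}\big).\tag{6.3}$$
*If also $\|f\|_\infty\le\iota/S_r$, then (6.3) holds with $\|f\|_1$ in place of $\mathrm{Cap}_r[f]$.*

*Proof.* For $t\in[r,R]$, put $\iota_t=\iota(r/t)^{d\kappa}$. Then $\|f\|_1\le\iota_tt^d/S_t$. Apply (5.8) at scale $t$ with $S=S_t\iota_t^{-1/\delta}$. By (6.2), the bracket in (5.8) is $O(t^{-\zeta}+\iota_t^{1-1/\delta})$. Integration gives (6.3).

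For the last claim, the inequality $1-e^{-x}\ge xe^{-x}$ yields
$$\mathrm{Cap}_r[f]\ge\|f\|_1\big(1-\Delta_r(\|f\|_\infty)/\chi_r\big),$$
and we use (6.2) again. ∎

### 6.3. Closing the estimates: Proof of Proposition 6.1

We fix, in this order, a small $\varepsilon$, a small $\iota$ and a large $\gamma_0$. For $\gamma\ge\gamma_0$, define $r,w,\nu,h$ by
$$\gamma=\iota r^d/S_r=\iota B^{-1/(\delta-1)}r^{d\kappa},\qquad w=2\gamma r^\sigma/\beta,\qquad \nu=w^{-q},\qquad h=\nu\gamma.$$
Then $r$ and $w$ are large, and (2.2) gives
$$\gamma\asymp B^{-a}w^g,\qquad h\asymp\gamma^{-\delta}B^{-ap}.\tag{6.4}$$
We claim that
$$m_L(h)\lesssim1/\gamma.\tag{6.5}$$

If $\nu\gamma^2\chi_L\le\varepsilon^{-2}$, this follows from $m_L(h)\le h\chi_L$. So assume otherwise. We have $\nu\gamma^2r^\sigma\le Cw^{2-q}\le C$, with $C$ independent of $\varepsilon$. Hence there is $R\in(2r,L]$ with
$$\nu\gamma^2\chi_R=\varepsilon^{-2}.$$
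Put $f=\gamma\mathbf 1_{B_r}/|B_r|$ and $f_v=f(\cdot-v)$. Then $f\le\beta wJ_R$ away from $0$, and Lemma 6.3 gives
$$\mathrm{Cap}_R[f]\ge(1-\varepsilon)\gamma.\tag{6.6}$$

*Step 1: the bound at scale $R$.* Work in $G_R$. Let $\mathcal H=\{v:W_v>w\}$ and $\pi=\mathbb E[W_0\mathbf 1_{\{K_0\cap\mathcal H\ne\emptyset\}}]$. At most $|\mathcal H|$ clusters meet $\mathcal H$, so the Cauchy–Schwarz inequality gives
$$\pi=\frac1n\mathbb E\sum_{K\cap\mathcal H\ne\emptyset}W(K)\le(\nu\chi_R)^{1/2}=\varepsilon h\chi_R.$$

Let $K'$ be the cluster of $0$ after deleting $\mathcal H$, with $K'=\emptyset$ if $0\in\mathcal H$. Given $K'$ and its weights, each $v\notin K'$ is, independently, conditioned to lie in $\mathcal H$ or to have no edge to $K'$. So $v$ lies in $\mathcal H$ and is adjacent to $K'$ with conditional probability at least $\nu(1-e^{-f_v(K')})$. Moreover,
$$\sum_{v\notin K'}(1-e^{-f_v(K')})\ge\gamma W(K')-\sum_v\varphi(f_v(K'))-W(K').$$
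By (6.6), $\mathbb E[W_0\sum_v\varphi(f_v(K_0))]\le\varepsilon\gamma\chi_R$. Since $K'\subset K_0$, it follows that
$$\pi\ge\mathbb E[W_0(1-e^{-hW(K')})]-(\varepsilon+1/\gamma)h\chi_R.$$
We have $K_0=K'$ unless $K_0$ meets $\mathcal H$. Therefore
$$m_R(h)\le2\pi+(\varepsilon+1/\gamma)h\chi_R\le4\varepsilon h\chi_R.$$
By concavity, $m_R(h')\le4\varepsilon h'\chi_R$ for all $h'\ge h$.

*Step 2: from $R$ to $L$.* Use marks with constant field $h$. Suppose that $0$ is connected to a mark in $G_L$. Then either its cluster $K$ in $G_R$ contains a mark, or an edge of $G_L\setminus G_R$ leads from $K$ to a vertex connected to a mark outside $K$. By (C1) and a union bound,
$$m_L(h)\le\mathbb E[W_0(1\wedge h'W(K))]\le2m_R(h'),\qquad h'=h+\beta\|J_L-J_R\|_1m_L(h).$$
Since $\|J_L-J_R\|_1\lesssim R^{-\sigma}$, Step 1 gives
$$m_L(h)\le8\varepsilon h\chi_R+C\varepsilon m_L(h),$$
with $C$ independent of $\varepsilon$. For small $\varepsilon$, this proves (6.5).

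By (6.4) and (6.5), we have $m_L(h)\lesssim(B^{ap}h)^{1/\delta}$ for all $h\le cB^{-ap}$. For larger $h$, the same bound follows from $m_L\le\mathbb EW$. Thus $A\lesssim A^{(ap)^2}$, and since $ap<1$, we conclude that $A\lesssim1$.

The upper bound in Proposition 6.1 is now (6.2). For the lower bound, every large $w$ arises from some $\gamma\asymp w^g$, with $r\asymp\ell(w)$. The estimate (6.6) holds for every $R\in[2r,L]$, and (5.9) completes the proof. ∎

From now on, we use Lemmas 6.2 and 6.3 with $A\asymp B\asymp1$ and $r_1\asymp\ell(w)$.

## 7. Exact effective weights: Proof of Theorem 2.2

### 7.1. A law of large numbers for the clusters of hubs

Consider a sequence of parameters with
$$w\to\infty,\qquad r/\ell(w)\to\infty,\qquad w^{2g-q}r^\sigma\to0.\tag{7.1}$$
Put $\nu=w^{-q}$, $y=y_r$ and $Y=y(w)\asymp w^gr^\sigma$. Fix $\varepsilon\in(0,1)$, and call the elements of $\mathcal H=\{v:W_v>\varepsilon w\}$ *hubs*. Let $G^\circ$ be $G_r$ with the hubs deleted.

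**Lemma 7.1.** *The following hold.*

*(a) For each $\varepsilon'>0$, the expected number of hubs $v$ such that $K_v$ contains another hub, or $|W(K_v)-y(W_v)|>\varepsilon'Y$, is $o(n\nu)$.*

*(b) For continuous $\Phi$ with $|\Phi(x)|\lesssim x^2$,*
$$\mathbb E\Big|\sum_{K\cap\mathcal H\ne\emptyset}\Phi(W(K)/Y)-\sum_{v\in\mathcal H}\Phi(y(W_v)/Y)\Big|=o(n\nu).$$

*(c) For $k=3,4$, and with $C$ independent of $\varepsilon$,*
$$\mathbb E\sum_{K\text{ in }G^\circ}(W(K)/Y)^k\le n\nu\big(C\varepsilon^{kg-q}+o(1)\big).$$

*(d) The sum of $(W(K)/Y)^2$ over the clusters of $G^\circ$ adjacent to a hub has mean $o(n\nu)$.*

*Proof.* Let
$$\Pi_r(w_1,w_2)=\sum_{v\ne0}\mathbb P(0\leftrightarrow v\mid W_0=w_1,W_v=w_2).$$
As in (5.3), $\partial_r\Pi_r\le\bar k_ry_r(w_1)y_r(w_2)$. Proposition 6.1 then gives
$$\Pi_r(w_1,w_2)\lesssim w_1w_2\log(2r)+(w_1w_2)^gr^\sigma.$$
Put $\langle x\rangle=x+x^g$ and $\omega=\nu(w^2\log(2r)+w^{2g}r^\sigma)$. By (7.1), $\omega\to0$. We have
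$$y(xw)\lesssim\langle x\rangle Y,\qquad\Pi_r(xw,x'w)\lesssim\langle x\rangle\langle x'\rangle\,\omega/\nu.\tag{7.2}$$
The variable $X=W/w$ satisfies $\mathbb P(X>x)\le\nu x^{-q}$. Since $2<q<3g$,
$$\mathbb E[\langle X\rangle^2;X>\varepsilon]\le C_\varepsilon\nu,\qquad\mathbb E[\langle X\rangle^k;X\le\varepsilon]\le C\nu\varepsilon^{kg-q}\quad(k=3,4).\tag{7.3}$$

Apply (C2) to the branch points of a tree spanning three or four vertices. With $W'$ an independent copy of $W$, this gives
$$\frac1n\mathbb E\sum_{K\text{ in }G^\circ}W(K)^3\le\mathbb E[y(W)^3;W\le\varepsilon w],$$
$$\frac1n\mathbb E\sum_{K\text{ in }G^\circ}W(K)^4\le\mathbb E[y(W)^4;W\le\varepsilon w]+3\,\mathbb E[y(W)^2\Pi_r(W,W')y(W')^2;W,W'\le\varepsilon w].$$
In the same way, the mean in (d) is at most
$$nY^{-2}\,\mathbb E[y(W)^2\Pi_r(W,W');W\le\varepsilon w<W'].$$
Now (7.2) and (7.3) prove (c) and (d).

For (a), condition on $W_v=xw$ with $x>\varepsilon$. The probability that $K_v$ contains another hub is at most $C_\varepsilon\omega\langle x\rangle$. Let $Q$ be the weight of the cluster of $v$ after the other hubs are deleted. By (C2),
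$$0\le y(xw)-\mathbb EQ\le\mathbb E[\Pi_r(xw,W)y(W);W>\varepsilon w]\le C_\varepsilon\omega\langle x\rangle Y,$$
$$\mathbb EQ^2-y(xw)^2\le\mathbb E[\Pi_r(xw,W)y(W)^2;W\le\varepsilon w]\le C\omega\langle x\rangle Y^2.$$
Thus $\mathbb E(Q-y(xw))^2\le C_\varepsilon\omega\langle x\rangle^2Y^2$. Chebyshev's inequality and integration over $x$ prove (a).

Part (a) implies (b) for compactly supported $\Phi$. For $M\geq1$, (5.1), (5.2) and (7.2) give
$$\mathbb E\sum_K(W(K)/Y)^2\mathbf 1_{\{W(K)>MY\}}\le2nY^{-2}\Delta_r(1/(MY))\lesssim n\nu M^{2-q}.$$
The corresponding sum over the values $y(W_v)$ obeys the same bound. Letting $M\to\infty$ proves (b). ∎

### 7.2. The nonlinearity generated by the hubs

Fix $\beta_*$. Let $C_-$ and $C_+$ be the infimum and supremum of all limit points of $y_r(w)/(w^g\chi_r)$ along admissible sequences. By Proposition 6.1, $C_\pm\asymp1$. Put
$$b_\pm=C_\pm^p\int_0^\infty p\,\varphi(z)z^{-p}\,dz.$$

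Consider a sequence with $\beta\to\beta_*$, and a scale $\ell\to\infty$ with $L/\ell\to\infty$. In Sections 7.2 and 7.3, set $r=\ell^{1-\zeta'}$. The constant $\zeta'\in(0,1/2)$ is chosen so small that $r^{-\zeta}(\ell/r)^{2\sigma}\to0$. Define
$$u_*=\ell^{-\sigma/(\delta-1)},\qquad f_*=u_*^\delta=u_*\ell^{-\sigma},\qquad N_\ell(t)=\frac{\psi_r(tu_*/\chi_r)}{\chi_rf_*}.$$

**Lemma 7.2.** *Along a subsequence, $N_\ell$ converges locally uniformly to a convex increasing function $N$ with $b_-t^\delta\le N(t)\le b_+t^\delta$.*

*Proof.* Let $w=u_*^{-1/g}$. Then $\ell(w)=\ell^{a/g}$, where $a/g<1/q<1/2$, and $w^{2g-q}r^\sigma=(r/\ell)^\sigma$. So (7.1) holds. Also $\nu=u_*^p$ and $\nu Y\asymp\chi_rf_*$.

Fix $t>0$ and put $h=tu_*/\chi_r$. Then $hY\asymp t$, and we may assume that $hY$ converges. Since $n\psi_r(h)=\mathbb E\sum_KW(K)\varphi(hW(K))$, Lemma 7.1(b),(c) gives
$$N_\ell(t)=\int_\varepsilon^\infty c_\ell(x)\varphi(tc_\ell(x))\,qx^{-q-1}dx+O(\varepsilon^{3g-q})+o(1),\qquad c_\ell(x)=\frac{y_r(xw)}{w^g\chi_r}.$$
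All limit points of $c_\ell(x)$ lie in $[C_-x^g,C_+x^g]$, and $c_\ell(x)\lesssim\langle x\rangle$. Take limits and then let $\varepsilon\downarrow0$. This shows that all limit points of $N_\ell(t)$ lie in $[b_-t^\delta,b_+t^\delta]$. Each $N_\ell$ is convex and increasing, so the claim follows. ∎

### 7.3. The equation for the cluster density

For $M>0$, put $\mu_M=2^d\beta_*(d+\sigma)/(\sigma M^\sigma)$. On $\mathbb R^d$, define
$$\mathcal L_M\phi(x)=\frac{\beta_*}2\int\big(2\phi(x)-\phi(x+z)-\phi(x-z)\big)\big(|z|^{-d-\sigma}-M^{-d-\sigma}\big)_+dz.$$

**Lemma 7.3.** *Fix $M$ and a continuous compactly supported $\mathsf f\ge0$ on $\mathbb R^d$. Let $R=M\ell$ and $f=f_*\mathsf f(\cdot/\ell)$. Along a further subsequence,*
$$\mathrm{Cap}_R[f]/(f_*\ell^d)\to\mu_M\int\mathsf u,$$
*where $\mathsf u\ge0$ is bounded and integrable, and satisfies, in the sense of distributions,*
$$(\mu_M+\mathcal L_M)\mathsf u+N(\mathsf u)=\mathsf f.\tag{7.4}$$

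*Proof.* Let $u=U_R[f]$. By Lemma 5.1, $u(x)\le T_R*f(x)\lesssim u_*e^{-c|x|/\ell}$. Translation invariance gives
$$|u(x+z)-u(x)|\le\chi_R\|f(\cdot+z)-f\|_\infty.$$
By the Arzelà–Ascoli theorem, a subsequence of $u(\lfloor\ell\,\cdot\rfloor)/u_*$, extended by zero outside the centered fundamental domain, converges uniformly and in $L^1$ to a function $\mathsf u$. Integrating (5.4) from $R$ to $L$ gives $\ell^\sigma/\chi_R\to\mu_M$. This proves the convergence of $\mathrm{Cap}_R[f]$. It remains to derive (7.4).

*Step 1: lowering the cut-off.* For $t\in[r,R]$, put
$$Q_t=\int_t^Rk_{t'}\,dt',\qquad F_t=f+Q_t*u,\qquad v_t=U_t[F_t].$$
Then $v_R=u$ and $\|F_t\|_\infty\lesssim u_*t^{-\sigma}$. By (5.6) and the chain rule,
$$\partial_tv_t=T_t^{F_t}\big(k_t*(v_t-u)\big)-e_t,\qquad\|e_t\|_\infty\lesssim u_*t^{-1-\zeta}.$$
By (5.4), $\exp\int_r^R\bar k_t\chi_t\,dt\asymp\chi_R/\chi_r$. So Grönwall's inequality gives
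$$\|v_r-u\|_\infty\lesssim u_*r^{-\zeta}(\ell/r)^\sigma=o(\chi_rf_*).$$
Write $F=F_r$ and $Q=Q_r$. We have shown that, uniformly in $x$,
$$u(x)=T_r*F(x)-\mathbb E[W_x\varphi(F(K_x))]+o(\chi_rf_*),\tag{7.5}$$
where $K_x$ is the cluster in $G_r$. In addition, (5.4) gives
$$\|Q\|_1=1/\chi_r-1/\chi_R+o(\ell^{-\sigma}).\tag{7.6}$$

*Step 2: the nonlinear term is local.* The kernel $\chi_rQ$ has mass $1+o(1)$. All but $o(1)$ of this mass lies within distance $\sqrt{r\ell}$ of $0$. By equicontinuity, uniformly for $|z-x|\le\sqrt{r\ell}$,
$$\chi_rF(z)=u(x)+o(u_*).$$
Let $\bar h\asymp u_*/\chi_r$ be an upper bound for both $F$ and $u/\chi_r$. Since $\varphi'(x)=1-e^{-x}$, Lemma 5.1 gives
$$\big|\mathbb E[W_x\varphi(F(K_x))]-\psi_r(u(x)/\chi_r)\big|\le o(\bar h)\Delta_r(\bar h)+C\bar h\chi_re^{-c\sqrt{\ell/r}}.$$
By (6.2) and $r^2\ge\ell$, we have $\Delta_r(\bar h)\lesssim\chi_r(r/\ell)^\sigma$. The right side is therefore $o(\chi_rf_*)$. Hence the expectation in (7.5) equals $\chi_rf_*\big(N(u(x)/u_*)+o(1)\big)$.

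*Step 3: testing.* Let $\phi$ be smooth with compact support, and put $\phi_\ell=\phi(\cdot/\ell)$. By symmetry and Lemma 5.1,
$$\chi_r^{-1}T_r*\phi_\ell=\phi_\ell+O(r^2/\ell^2).$$
We have $\|F\|_1\lesssim f_*\ell^d(\ell/r)^\sigma$ and $\sigma<2$. So this error contributes $o(f_*\ell^d)$ when paired with $F$. Pairing (7.5) with $\phi_\ell/\chi_r$ and using (7.6), we get
$$\big\langle\phi_\ell/\chi_R+\|Q\|_1\phi_\ell-Q*\phi_\ell,\ u\big\rangle+f_*\big\langle\phi_\ell,N(u/u_*)\big\rangle=\langle\phi_\ell,f\rangle+o(f_*\ell^d).$$
Here $Q(z)=\beta((|z|\vee r)^{-d-\sigma}-R^{-d-\sigma})_+$. Convergence of Riemann sums gives, uniformly,
$$\ell^\sigma\big(\|Q\|_1\phi_\ell-Q*\phi_\ell\big)=(\mathcal L_M\phi)(\cdot/\ell)+o(1).$$
Dividing by $f_*\ell^d$ proves (7.4). ∎

### 7.4. Comparison and scaling: Completing the proof of Theorem 2.2

*Comparison.* The operator $-\mathcal L_M$ generates a symmetric Lévy process. So for $\Lambda>0$, the resolvent $(\mu_M+\Lambda+\mathcal L_M)^{-1}$ is convolution with a positive measure of mass $1/(\mu_M+\Lambda)$. Equation (7.4) is equivalent to
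$$\mathsf u=(\mu_M+\Lambda+\mathcal L_M)^{-1}\big(\mathsf f+\Lambda\mathsf u-N(\mathsf u)\big).$$
Take any $H\ge\|\mathsf f\|_\infty/\mu_M$, and take $\Lambda$ larger than the Lipschitz constant of $N$ on $[0,H]$. The right side is then an increasing $L^1$-contraction on the integrable functions with values in $[0,H]$. Hence (7.4) has a unique non-negative bounded integrable solution, and this solution decreases when $N$ increases.

*Scaling.* For $\varepsilon\in(0,1)$, choose a continuous $\omega_\varepsilon$ with values in $[0,1]$ and compact support in $\mathbb R^d\setminus\{0\}$, equal to $1$ on $\{\varepsilon\le|x|\le1/\varepsilon\}$. Put
$$\mathsf f_{\varepsilon,t}(x)=\beta_*|x|^{-d-\sigma}\omega_\varepsilon(x/t).$$
Let $\mathsf u$ solve (7.4) with cut-off $tM$, source $\mathsf f_{\varepsilon,t}$ and $N(v)=bv^\delta$. Define $\mathcal K_{\varepsilon,M}(b,t)=\mu_{tM}\int\mathsf u$.

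If $\mathsf u$ is the solution for $(b,1)$, then $t^{-d}\mathsf u(\cdot/t)$ is the solution for $(bt^{d(\delta-1)-\sigma},t)$. Since $d(\delta-1)-\sigma=\sigma/a$,
$$\mathcal K_{\varepsilon,M}(bt^{\sigma/a},t)=t^{-\sigma}\mathcal K_{\varepsilon,M}(b,1).\tag{7.7}$$

*Approximation.* Take an admissible sequence $(L,\beta,w,R)$, put $\ell=\ell(w)$, and fix $t$. Then $f_*\ell^d=w^g$ and $f_*\ell^{d+\sigma}=w$. Let $f=f_*\mathsf f_{\varepsilon,t}(\cdot/\ell)$. We make three comparisons.

- By (5.9), $y_R(w)/\chi_R=\mathrm{Cap}_R[\beta wJ_R]+o(w^g)$.
- By (6.1), the restrictions of $\beta wJ_R$ and $f$ to $B_{\varepsilon t\ell}$ both have $\mathrm{Cap}_R$ at most $C\varepsilon^cw^g$. Outside this ball, the two fields differ by at most $(C\varepsilon^\sigma+o(1))w^g$ in $\|\cdot\|_1$.
- By (5.7) and (6.3), $|\mathrm{Cap}_R[f]-\mathrm{Cap}_{tM\ell}[f]|\le(C_\varepsilon M^{-d\kappa(1-1/\delta)}+o(1))w^g$ for large $M$.

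Combine these with Lemmas 7.2 and 7.3 and the comparison principle. Every limit point of $y_R(w)/(w^g\chi_R)$ then lies in
$$\big[\mathcal K_{\varepsilon,M}(b_+,t)-\mathrm{err},\ \mathcal K_{\varepsilon,M}(b_-,t)+\mathrm{err}\big].$$
The error does not depend on the sequence. It tends to $0$ as $M\to\infty$ and then $\varepsilon\to0$.

Use the upper bound with $t=1$, and the lower bound with $t=(b_+/b_-)^{a/\sigma}$. By (7.7),
$$C_+\le(b_+/b_-)^aC_-=(C_+/C_-)^{ap}\,C_-.$$
Since $ap<1$, we conclude that $C_+=C_-$. ∎

## 8. Metric space limit: Proof of Theorem 2.1

### 8.1. The critical window

In this section, the blobs $K_1,K_2,\dots$ are the clusters of $G_L$, in order of decreasing weight. Put $\chi=\chi_L$, $w=n^{1/q}$ and $Y=y_L(w)$.

We have $\ell(w)^d=n^{(1+a)/q}\ll n$ and $w^{2g-q}L^\sigma=n^{s-\eta}\to0$. So (7.1) holds with $r=L$, and $n\nu=1$ and $Y\asymp n^\alpha\chi$.

The function $\beta\mapsto\beta\chi$ increases continuously from $0$ to $\infty$. Define $\beta_n(0)$ by $\beta\chi=L^\sigma$. Let $\varsigma_n\asymp n^{s-\eta}$ be the value of $Y^2/(n\chi)$ at $\beta_n(0)$. For large $n$, define $\beta_n(\lambda)\in I_n$ by
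$$\beta\chi=L^\sigma(1+\lambda\varsigma_n).\tag{8.1}$$
Lemma 5.2 gives $(\beta_n(\lambda)-\beta_n(0))/\lambda\asymp n^{-\eta}$.

From now on $\beta=\beta_n(\lambda)$. Applying Theorem 2.2 along subsequences on which $\beta$ converges, we obtain
$$Y^2/(n\chi)\sim\varsigma_n,\qquad y_L(xw)/Y\to x^g\quad(x>0).\tag{8.2}$$

### 8.2. Entrance boundary conditions for the blobs

Write $\mathrm d$ for the graph distance in $G_L$, and define
$$\Sigma=\sum_iW(K_i)^2,\qquad\Sigma_k=\sum_{x,z}W_xW_z\mathbf 1_{\{\mathrm d(x,z)\le k\}},\qquad\mathcal D=\sum_{x\leftrightarrow z}W_xW_z\,\mathrm d(x,z).$$
Both $\Sigma$ and $\Sigma_k$ are sums over $x$ of increasing functionals of $K_x$. In the second moment, separate the pairs lying in the same cluster and apply (C1) to the others. For the same sums computed in $G^\circ$, this gives
$$\mathrm{Var}(\Sigma^\circ),\ \mathrm{Var}(\Sigma_k^\circ)\le\mathbb E\sum_{K\text{ in }G^\circ}W(K)^4\le Y^4\big(C\varepsilon^{4g-q}+o(1)\big).\tag{8.3}$$

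**Lemma 8.1.** *In $\ell^3\times\mathbb R$,*
$$\big((W(K_i)/Y)_i,\ (\Sigma-n\chi)/Y^2\big)\xrightarrow{d}(\boldsymbol\theta,Z).$$

*Proof.* The ordered values $W_v/w$ converge in law to $(\Gamma_i^{-1/q})_i$. By (8.2) and Lemma 7.1(a), the weights of the blobs containing a hub, divided by $Y$, converge to those $\theta_i$ that exceed $\varepsilon^g$. By Lemma 7.1(b) and (7.2), the mean of the sum of their squares also converges.

By Lemma 7.1(c), the other blobs contribute at most $C\varepsilon^{3g-q}+o(1)$ to the expected sum of cubes. By Lemma 7.1(d), their contribution to $\Sigma$ differs from $\Sigma^\circ$ by $o(Y^2)$ in $L^1$. The fluctuations of $\Sigma^\circ$ are bounded by (8.3). Since $\mathbb E\Sigma=n\chi$, letting $\varepsilon\downarrow0$ proves the lemma. ∎

**Lemma 8.2.** *For every $\varepsilon>0$, with high probability all blobs have diameter at most $\chi n^\varepsilon$. If $\bar{\mathcal D}$ denotes the mean of $\mathcal D$ at $\beta_n(0)$, then $\bar{\mathcal D}\asymp n\chi^2$ and $\mathcal D/\bar{\mathcal D}\xrightarrow{\mathbb P}1$.*

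*Proof.* Choose $j$ edges on a geodesic and apply (C2). This gives
$$\mathbb E\sum_{x\leftrightarrow z}W_xW_z\binom{\mathrm d(x,z)}{j}\le n\chi\,(\beta\|J\|_1\chi)^j.$$
The case $j=1$ gives $\mathbb E\mathcal D\lesssim n\chi^2$. Put $k_0=\lfloor\chi n^\varepsilon\rfloor$. Taking $j$ large shows that pairs at distance above $k_0$ contribute $o(1)$ to $\mathbb E\mathcal D$. This proves the diameter bound.

Every edge whose removal separates $x$ from $z$ lies on each geodesic between them. So Russo's formula and Lemma 5.2 give $\mathbb E\mathcal D\ge n\beta\,\partial_\beta\chi\gtrsim n\chi^2$.

For concentration, take the hubs to be the vertices of weight above $w/2$. Then
$$0\le\Sigma_k-\Sigma_k^\circ\le\sum_{K\cap\mathcal H\ne\emptyset}W(K)^2,$$
and the right side has mean $O(Y^2)$. By (8.3), $\mathbb E|\Sigma_k-\mathbb E\Sigma_k|\lesssim Y^2$ uniformly in $k$.

A path that is present at only one of the parameters $\beta_n(0)$ and $\beta_n(\lambda)$ uses an added edge. By (C2), the two values of $\mathbb E\Sigma_k$ therefore differ by $O(n\chi^2n^{-\eta})=O(Y^2)$. The same bounds hold for $\Sigma$.

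Finally, $\mathcal D=\sum_{0\le k<k_0}(\Sigma-\Sigma_k)$ up to a non-negative term of mean $o(1)$. Hence $\mathbb E|\mathcal D-\bar{\mathcal D}|\lesssim k_0Y^2$, which is $o(n\chi^2)$ for $\varepsilon<\eta-s$. ∎

**Lemma 8.3.** *Let $\bar v=\mathbb E[W_0|K_0|]/\chi$, where $K_0$ is the blob of the origin. Then $\bar v\asymp1$, its values at $\beta_n(\lambda)$ and $\beta_n(0)$ differ by $o(1)$, and*
$$\mathbb E\sum_{i\ge1}\big(|K_i|-\bar vW(K_i)\big)^2=o(n\chi).$$

*Proof.* By (C3), $\bar v\asymp1$. The functionals $|K|$ and $W(K)-|K|$ are increasing and sum to $W(K)$. So between the two parameters, $\mathbb E[W_0|K_0|]$ changes by at most the change in $\chi$, which is $o(\chi)$.

Put $\Xi(K)=|K|-\bar vW(K)$. In $G_r$, let
$$P_r=\frac1n\mathbb E\sum_K\Xi(K)W(K),\qquad \tilde P_r=\frac1n\mathbb E\sum_K\Xi(K)^2.$$
Differentiate as in (5.3), and use (C1) to bound each defect by that of $W_vW(K_v)$. This gives
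$$\partial_rP_r=\bar k_r\chi_rP_r+O(\bar k_r\chi_r^2\epsilon_r),\qquad\partial_r\tilde P_r=\bar k_rP_r^2+O(\bar k_r\chi_r^2\epsilon_r).$$
Thus $\partial_r(P_r/\chi_r)=O(r^{-1-\zeta})$. Since $P_L=0$, we get $|P_r|\lesssim r^{\sigma-\zeta}$. Therefore
$$\tilde P_L\lesssim1+\int_1^Lr^{\sigma-1-\zeta}dr=o(\chi).\qquad∎$$

### 8.3. Completing the proof of Theorem 2.1

The full graph is obtained from $G_L$ by adding $\mathrm{Poisson}(\beta L^{-d-\sigma}W_xW_z)$ edges between each pair $x\ne z$. Put
$$V=n\chi/Y\asymp n^\rho,\qquad x_i=W(K_i)/V,\qquad t_n=\beta L^{-d-\sigma}V^2.$$
Given $G_L$ and the weights, blobs $i$ and $i'$ are joined independently with probability $1-e^{-t_nx_ix_{i'}}$.

By (8.1), (8.2) and Lemma 8.1, $\varsigma=\sum x_i^2$ satisfies $\varsigma/\varsigma_n\xrightarrow{\mathbb P}1$, and
$$\big(\mathbf x/\varsigma,\ t_n-1/\varsigma\big)\xrightarrow{d}(\boldsymbol\theta,\lambda+Z).$$
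By Skorohod's theorem, we may assume that this convergence and those supplied by Lemmas 8.2 and 8.3 hold almost surely. We now condition on $G_L$ and the weights. Theorem 4.1(a) then applies.

*Averaging over a component.* Explore the graph on the blobs by the breadth-first walk of [A, Section 3.1]. The blobs appear in size-biased order, which we realize by independent exponential clocks $E_i$ of rates $x_i$. The components are explored one after another, also in size-biased order.

Given the graph, the expected mass explored before $\mathcal C_j$ is at most
$$\sum_{j'}\mathrm{mass}(\mathcal C_{j'})^2\big/\mathrm{mass}(\mathcal C_j),$$
and this quantity is tight.

Let $0\le v_i\le n^\varepsilon$ with $\varepsilon<\eta-s$, and suppose that $\hat v=\sum x_i^2v_i/\varsigma$ is bounded. Since $\sum x_i^3=O(\varsigma^3)$, the increasing process
$$t\mapsto\sum_ix_iv_i\mathbf 1_{\{E_i\le t/\varsigma\}}$$
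has mean $\hat vt+O(n^\varepsilon\varsigma)$ and variance $O(n^{2\varepsilon}\varsigma^2)$. It therefore equals $\hat vt+o_{\mathbb P}(1)$, uniformly on compact intervals. The case $v_i\equiv1$ shows that $\mathcal C_j$ is fully explored by a tight value of $t$. Comparing the two cases gives
$$\sum_{i\in\mathcal C_j}x_iv_i=\hat v\sum_{i\in\mathcal C_j}x_i+o_{\mathbb P}(1).\tag{8.4}$$
Also, $\mathbb E\sum_ix_i^2\mathbf 1_{\{E_i\le t/\varsigma\}}=O(\varsigma^2)$, so
$$\sum_{i\in\mathcal C_j}x_i^2=O_{\mathbb P}(\varsigma^2).\tag{8.5}$$

*Extra edges.* Given the graph on the blobs, the expected number of added edges inside the blobs of $\mathcal C_j$ is at most $t_n\sum_{i\in\mathcal C_j}x_i^2=o_{\mathbb P}(1)$.

Next, fix $c>0$. The probability that a component of mass at least $2c$ contains two blobs joined by more than one edge is at most
$$t_n^2\,\varsigma\ \mathbb E\sum_ix_i^2\mathbf 1_{\{\text{the component of }i\text{ has mass at least }c\}}.$$
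Here $t_n^2\varsigma\sim1/\varsigma$. The sum is at most $\varsigma$, and it is $o_{\mathbb P}(\varsigma)$ by (8.5). So the bound tends to $0$. With high probability, the component of the full graph corresponding to $\mathcal C_j$ is therefore exactly $\mathcal C_j^{\rm bl}$, where $\mu_i$ is proportional to the weights.

*Distances.* Apply (8.4) with $v_i=u_i/\chi$. By Lemma 8.2,
$$\bar u_j=(1+o_{\mathbb P}(1))\,\mathcal D/\Sigma=(1+o_{\mathbb P}(1))\,\bar{\mathcal D}/(n\chi).$$
Define $D_n=\bar{\mathcal D}/(n\chi\varsigma_n)$, with $\chi$ evaluated at $\beta_n(0)$. Then $D_n\asymp n^\eta$ and $(1+\bar u_j)/\varsigma=(1+o_{\mathbb P}(1))D_n$. All blobs have diameter $O(n^{s+\varepsilon})=o(D_n)$. Theorem 4.1(b) now gives
$$\big(D_n^{-1}\mathcal C_j^{\rm bl}\big)_j\xrightarrow{d}\big(\mathscr M_j(\boldsymbol\theta,\lambda+Z)\big)_j,$$
jointly with the convergence of the masses.

*Sizes and the uniform measure.* Apply (8.4) with $v_i=\big||K_i|/W(K_i)-\bar v\big|$. By Lemma 8.3 and the Cauchy–Schwarz inequality, $\hat v\to0$. Thus
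$$\sum_{i\in\mathcal C_j}\big||K_i|-\bar vW(K_i)\big|=o_{\mathbb P}(V).$$
Let $V_n\asymp n^\rho$ be the value of $\bar vV$ at $\beta_n(0)$. The last display shows that the number of vertices of $\mathcal C_j^{\rm bl}$, divided by $V_n$, converges to $\xi_j$.

It also shows that a uniform vertex and a weight-biased vertex of $\mathcal C_j^{\rm bl}$ can be coupled to lie in the same blob with probability $1-o_{\mathbb P}(1)$. Since blob diameters are $o(D_n)$, the two measures give the same Gromov-weak limit.

Finally, the $\xi_j$ are distinct and tend to $0$, and the size of a component is at most its weight. So for each fixed $j$, with high probability, ordering by weight and ordering by size select the same first $j$ components. This completes the proof of Theorem 2.1. ∎
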